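# Beyond One Half for Maximum Planar Subgraph

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time 0.516-approximation algorithm for Maximum Planar Subgraph with arbitrary nonnegative edge weights. The best previous ratios were 4/9 + 1/747 ≈ 0.446 without weights and 25/72 ≈ 0.347 with weights. The method also improves the known ratios for maximum-weight series-parallel and outerplanar subgraphs.

## 1. Introduction

Given a graph $G$ with nonnegative rational edge weights $w$, *Maximum Planar Subgraph* (MPS) asks for a planar subgraph of maximum weight. We write OPT for this weight. The problem is APX-hard even with unit weights [3]. Exact methods, such as that of Chimani and Wiedera [9], use integer programming and have no polynomial time bound.

**Previous results.** A maximum spanning tree is a 1/3-approximation.

- For unit weights, Călinescu, Fernandes, Finkler and Karloff [3] obtained 4/9 by computing a maximum triangular cactus. Călinescu and Uniyal [7] improved this to 4/9 + 1/747 in 2024.
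- For general weights, the best ratio was 1/3 + 1/72 = 25/72, due to Călinescu, Fernandes, Karloff and Zelikovsky [4].

The ratio 1/2 is a natural barrier. The planar graph $K_{2,t}$ has $2t$ edges, but its subgraphs that are outerplanar or have blocks of bounded size have only $t+O(1)$ edges. The approach of Chalermsook and Schmid [8], which maximizes the number of triangular faces, also stops at 1/2.

**New results.** We pass this barrier, and do so for general weights.

**Theorem A.** *Weighted MPS has a deterministic polynomial-time 0.516-approximation algorithm.*

**Theorem B.** *For every fixed $\varepsilon>0$, deterministic polynomial-time algorithms achieve the following ratios:*

1. *$5/9-\varepsilon$ for weighted MPS on graphs of any fixed maximum degree;*
2. *$0.54$ for maximum-weight series-parallel ($K_4$-minor-free) subgraph;*
3. *$\ln 2-\varepsilon$ for maximum-weight outerplanar subgraph.*

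For series-parallel subgraphs, 7/12 is known for unit weights [5]. With weights, I know of no earlier ratio above the trivial 1/2. For outerplanar subgraphs, the best ratios were 2/3 with weights and 7/10 without; see [6].

The exponents in our running times are very large constants, so the algorithms are not practical as stated. The ratios are not claimed to be tight.

**Method.** We maintain a planar graph together with an auxiliary spanning tree. Each edge of the planar graph depends on a short path in the tree. To insert a new planar piece, we remove some tree edges and discard everything that depends on them. The choice is guided by a potential in which an edge depending on $k$ tree edges counts $z^k$ times its weight, while $z$ rises slowly from 0 to 1. Such an edge in a comparison solution is then recovered with coefficient $\int_0^1 z^{k-1}dz=1/k$.

We show that a near-optimal solution splits into bounded clusters, each attached to at most two earlier vertices. This already gives $1/2-\varepsilon$. To go further we insert pieces of unbounded size, which are found by a nested run of the same procedure.

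Several ingredients have precedents. Witness trees come from Steiner tree algorithms [2, 15]. The potential is related to non-oblivious local search [11] and distorted greedy algorithms [13]. A factor $1/k$ appears for auctions with hypergraph valuations [1]. Unbounded pieces glued along an edge generalize the "spruces" of [5].

**Facts used.**

- **(F1)** If two planar graphs intersect in exactly one vertex, or in exactly one edge and its ends, then their union is planar.
- **(F2)** Every planar graph is a union of three forests [14].
- **(F3)** (Dvořák and Sereni [10].) For every integer $a\ge2$, every planar graph has a random vertex set that contains each vertex with probability at most $1/a$ and whose deletion leaves treedepth $O(a^3\log a)$. For planar graphs of maximum degree at most $\Delta$, one can instead leave components of size bounded in terms of $a$ and $\Delta$.

In (F3), each edge is lost with probability at most $2/a$, and a graph of treedepth $h$ has no path on $2^h$ vertices. Hence:

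- **(F3′)** For every $\varepsilon>0$ there is an $L$ such that every edge-weighted planar graph has a subgraph with at least a $1-\varepsilon$ fraction of its weight and no path on more than $L$ vertices.

We add an isolated vertex $\rho$ to the input, and then give every non-edge weight zero. We may therefore work in the complete graph on a set $V$ of $n$ vertices and discard the added edges at the end.

## 2. Exchanges in a spanning tree

Let $Y$ be a finite set. A *link* is an auxiliary edge between two elements of $Y$. Parallel links are distinct objects, and two of them form a cycle.

A *valued forest* $(I,f)$ is a forest $I$ of links together with a list $f$ of *items*. Each item has a nonnegative *value* and a nonempty *support* contained in $I$. We write
$$f(z)=\sum_{\text{items}}\text{value}\cdot z^{|\text{support}|}.$$
Thus $f(1)$ is the total value.

A *state* is a valued forest $(B,F)$ in which $B$ is a spanning tree of $Y$. An *exchange* consists of a valued forest $(I,f)$ with fresh links and a set $R\subseteq B$ such that $(B\setminus R)\cup I$ is a spanning tree. Performing the exchange replaces $B$ by this tree, deletes all items whose support meets $R$, and adds the items of $f$.

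Given $z\in(0,1]$ and prices $p:B\to\mathbb R_{\ge0}$, the *profit* of the exchange is $f(z)-p(R)$. The empty exchange has profit zero. For a forest $I$, put
$$c(I)=\min\{p(R): R\subseteq B,\ (B\setminus R)\cup I\text{ is a spanning tree}\}.$$
Kruskal's algorithm finds a minimizer: start from $I$ and scan $B$ in order of decreasing price.

The next lemma is a standard consequence of matroid exchange (compare [12]).

**Lemma 1.** *If $I_1,\dots,I_k$ are disjoint and their union $I$ is a forest, then $\sum_j c(I_j)\le p(B)$.*

*Proof.* Let rk denote graphic matroid rank. For $t\ge0$ put $B_t=\{e\in B:p(e)>t\}$ and $h_t(J)=\operatorname{rk}(J\cup B_t)-|B_t|$. Kruskal's algorithm, started from a forest $J$, discards exactly $|J|-h_t(J)$ links of $B_t$. Hence
$$c(J)=\int_0^\infty\bigl(|J|-h_t(J)\bigr)\,dt.$$
The function $h_t$ is submodular and vanishes on the empty set. Therefore
$$\sum_j\bigl(|I_j|-h_t(I_j)\bigr)\le |I|-h_t(I)\le |B_t|,$$
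where the last step uses $\operatorname{rk}(I\cup B_t)\ge|I|$. Integrate over $t$. ∎

**Lemma 2.** *Let $d,\Lambda$ be positive integers and let $0<\delta<1$. Let $A:(0,1]\to\mathbb R_{\ge0}$ be such that $A(z)/z$ is nondecreasing. Suppose that an oracle, given any $z,B,p$, returns an exchange whose supports have size at most $d$ and whose profit is at least*
$$\max\{0,\ (A(z)-p(B))/\Lambda\}.$$
*Then, starting from any spanning tree with no items, a sequence of $\operatorname{poly}(d,\Lambda,1/\delta)$ oracle exchanges reaches a state of total value at least*
$$(1-\delta)\int_0^1\frac{A(z)}z\,dz.$$
*The procedure does not need to know $A$.*

*Proof.* Put $m=\max\{\Lambda,\lceil 2d/\delta\rceil\}$, $N=\lceil 2m/\delta\rceil$ and $z_i=i/N$. Call the initial state $(B_m,F_m)$. For $i=m+1,\dots,N$, price each $e\in B_{i-1}$ at
$$p(e)=\sum_{\text{items of }F_{i-1}\text{ whose support contains }e}\text{value}\cdot z_i^{|\text{support}|}.$$
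Call the oracle on $z_i,B_{i-1},p$ and perform its exchange to obtain $(B_i,F_i)$.

Fix $i$, and put $\gamma=1-1/i=z_{i-1}/z_i$ and $\eta=\gamma^{d-1}/i$. Since $\eta\le1/\Lambda$, the profit is at least $\eta(A(z_i)-p(B_{i-1}))$. The deleted items contribute at most $p(R)$ to $F_{i-1}(z_i)$. Thus
$$F_i(z_i)\ge F_{i-1}(z_i)-\eta\,p(B_{i-1})+\eta A(z_i).$$

An item of value $v$ and support size $k\le d$ contributes $vz_i^k(1-k\eta)$ to the first two terms on the right. Since
$$1-\gamma^k=(1-\gamma)(1+\gamma+\dots+\gamma^{k-1})\ge k\eta,$$
this contribution is at least $vz_{i-1}^k$. Also $\gamma^{d-1}\ge1-\delta/2$, so
$$F_i(z_i)-F_{i-1}(z_{i-1})\ \ge\ \frac{\gamma^{d-1}}N\cdot\frac{A(z_i)}{z_i}\ \ge\ (1-\delta/2)\int_{z_{i-1}}^{z_i}\frac{A(z)}z\,dz.$$

Sum over $i$. The integrand is nondecreasing and $z_m\le\delta/2$, so the omitted interval $(0,z_m]$ carries at most a $\delta/2$ fraction of the integral. Finally, $(1-\delta/2)^2\ge1-\delta$. ∎

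A *catalog* is an explicit list of nonempty valued forests. A *packing* is a family of catalog entries whose links, taken as distinct copies, together form a forest.

**Corollary 3.** *Given a catalog, let $A(z)$ be the maximum of $\sum_j f_j(z)$ over all packings. Starting from any spanning tree with no items and inserting copies of catalog entries, we can reach a state of total value at least $(1-\delta)\int_0^1A(z)\,dz/z$. The time is polynomial in $|Y|$, the size of the catalog and $1/\delta$.*

*Proof.* The function $A(z)/z$ is a maximum of nondecreasing functions. Let the oracle choose an entry maximizing $f(z)-c(I)$, or the empty exchange if that is better. A best packing has fewer than $|Y|$ entries, and by Lemma 1 their profits sum to at least $A(z)-p(B)$. Apply Lemma 2 with $\Lambda=|Y|$. ∎

Note that the best packing may vary with $z$.

### Planar pieces

A *piece* $(I,Q)$ consists of a tree $I$ of links and a simple planar graph $Q$ on the same subset of $V$. We regard it as a valued forest. Its items are the edges $e$ of $Q$. The value of $e$ is $w(e)$, and its support is the path of $I$ between the ends of $e$.

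**Lemma 4.** *If we start with no items and every exchange inserts a piece, then the items of every state are distinct edges that form a planar graph.*

*Proof.* Group the links of the current tree by the exchange that inserted them, with one further group for the initial links. Split each group into connected components. This partitions the links into subtrees.

The support of each surviving item lies in one subtree. The items belonging to a subtree form a subgraph of a single piece, and hence a simple planar graph on the vertices of that subtree.

The subtrees can be ordered so that each meets the union of the preceding ones in exactly one vertex. So no edge occurs twice, and (F1) gives planarity. ∎

## 3. The structure of a near-optimal solution

**Lemma 5.** *For every $\varepsilon>0$ there is a constant $K$ such that every instance has a planar graph $H$ with $w(H)\ge(1-\varepsilon)\mathrm{OPT}$ and the following structure.*

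*The vertices of $H$ are partitioned into* clusters *of size at most $K$. The clusters are the nodes of a rooted tree with root $\{\rho\}$. Each non-root cluster $D$ has a set $P(D)$ of one or two* poles*, which are vertices in proper ancestors of $D$. The root has no poles. Moreover:*

*(a) Every edge of $H$ lies inside a cluster or joins a cluster to one of its poles.*

*(b) If $C$ is the parent of $D$, then $P(D)\cap C\ne\emptyset$ and $P(D)\subseteq C\cup P(C)$.*

*(c) If a cluster has two poles, they are adjacent in $H$.*

*Proof.* Apply (F3′) to an optimal solution on $V\setminus\{\rho\}$. Join $\rho$ by one edge to each component of the result. Call this planar graph $H$, and take a depth-first search tree of $H$ rooted at $\rho$. Every vertex has at most $L$ proper ancestors.

Let $T_v$ be the set of descendants of $v$, including $v$. Let $N_v$ be the set of neighbors of $T_v$ outside $T_v$. All vertices of $N_v$ are proper ancestors of $v$.

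Call $v$ a *top* if $|N_v|\le2$. The cluster of a top $v$ consists of $v$ and the non-top vertices whose nearest top ancestor is $v$. Its pole set is $N_v$, and its parent is the cluster containing the parent of $v$. The vertex $\rho$ and its children are tops, so the root cluster is $\{\rho\}$.

*Cluster size.* If the sets $N_v$ of three siblings contained a common triple, contracting their subtrees would give a $K_{3,3}$ minor. Each vertex therefore has at most $2\binom L3\le L^3$ children that are not tops. So we may take $K=\sum_{i=0}^L L^{3i}$.

*Property (a).* Every edge joins a vertex to one of its ancestors. If that ancestor is outside the vertex's cluster, it lies above the top of the cluster and is a pole.

*Property (b).* Let $v$ be the top of $D$. Its parent lies in $P(D)\cap C$. A pole of $D$ outside $C$ lies above the top of $C$ and has a neighbor in $T_v$, so it belongs to $P(C)$.

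*Property (c).* Suppose that $N_v=\{a,b\}$, where $a$ is the parent of $v$, and that $ab\notin E(H)$. Both
$$H[T_v\cup\{a,b\}]+ab\qquad\text{and}\qquad(H-T_v)+ab$$
are minors of $H$. For the first, use the tree path from $a$ to $b$. For the second, contract $T_v$ into $a$. By (F1), $H+ab$ is planar.

Adding $ab$ changes no set $N_u$. Indeed, if $T_u$ contains exactly one of $a,b$, then it contains $a$ and hence $T_v$, so already $b\in N_u$. We can therefore add all the missing edges one at a time. This does not decrease the weight. ∎

## 4. The algorithm

Fix $\varepsilon=10^{-4}$, take $K$ from Lemma 5, and put $\delta=\varepsilon/n$.

A *host* is a piece $(S,Q)$ on a set $U$ of at most $K+1$ vertices in which $S$ is a star. A *guest* of this host consists of:

- an ordered pair $(a,b)$ with $ab\in E(Q)$;
- a nonempty set $D\subseteq V\setminus U$ with $|D|\le K$;
- a planar graph $Q'$ on $D\cup\{a,b\}$ that contains $ab$.

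The *links of the guest* are $J=\{av:v\in D\}$. There are $n^{O(K)}$ hosts, each with $n^{O(K)}$ guests.

Fix $z$, and let $\ell\in\{1,2\}$ be the distance between $a$ and $b$ in $S$. We turn the edges of $Q'-ab$ into items as follows, where $u,v\in D$.

| Edge | Value | Support |
|---|---|---|
| $av$ | $z\,w(av)$ | $\{av\}$ |
| $bv$ | $z^{1+\ell}\,w(bv)$ | $\{av\}$ |
| $uv$ | $z^2\,w(uv)$ | $\{au,av\}$ |

In each row, the exponent of $z$ is the distance between the ends of the edge in the tree $S\cup J$. Let $\alpha$ be the total value of the items in the first two rows, and $\beta$ the total value of those in the third. In a new variable $y$, the polynomial of the guest is $\alpha y+\beta y^2$.

**Lemma 6.** *Suppose we are given $z$, a spanning tree $B$ of $V$, prices $p$, and a host $(S,Q)$ with polynomial $g$. In polynomial time we can find an exchange that inserts a piece with supports of size at most 3 and has the following property.*

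*Take any guests of the host with pairwise disjoint sets $D_j$, and any numbers $s_j\in[0,1]$. Put $J(t)=\bigcup_{j:\,s_j>t}J_j$. Then the profit of the exchange is at least*
$$(1-\delta)\Bigl[g(z)+\sum_j\Bigl(s_j(\alpha_j+\beta_j)-\frac{s_j^2}{2}\beta_j\Bigr)\Bigr]-\int_0^1c\bigl(S\cup J(t)\bigr)\,dt-\delta\,p(B).\tag{1}$$

*Proof.* Let $Y$ be obtained from $V$ by identifying $U$ to a single vertex. Links on $Y$ remember their original ends. Form a catalog on $Y$ containing

- all guests of the host;
- each link $e\in B$ that is not a loop on $Y$, with a single item of value $p(e)$ and support $\{e\}$.

Run Corollary 3 in the variable $y$, starting from a spanning tree of $Y$ contained in $B$. Let $X$ be the total value obtained.

*The exchange.* The final tree consists of a set $J^*$ of guest links and copies of a set $B^*\subseteq B$. No link of $B$ occurs twice, since its copies are parallel. Thus $S\cup J^*\cup B^*$ is a spanning tree of $V$.

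Every vertex outside $U$ meets at most one link of $J^*$, since two such links would be parallel on $Y$. So $S\cup J^*$ is a tree. Each inserted guest retains the links to some subset $D^*\subseteq D$, and these subsets are pairwise disjoint. The surviving items of that guest are the edges of $Q'[D^*\cup\{a,b\}]-ab$.

Add all these edges to $Q$. By (F1), the result $Q^*$ is planar. Our exchange inserts the piece $(S\cup J^*,Q^*)$ and removes $B\setminus B^*$. The supports of this piece have size at most 3.

Let $f$ be the polynomial of the piece. By the choice of exponents in the table, $f(z)-g(z)$ is the total value of the surviving guest items. Hence $X\le f(z)-g(z)+p(B^*)$, and
$$\text{profit}=f(z)-p(B)+p(B^*)\ \ge\ g(z)+X-p(B).\tag{2}$$

*A lower bound on $X$.* For each $t\in[0,1)$, the tree $S\cup J(t)$ extends to a spanning tree of $V$ by links of $B$ with total price $p(B)-c(S\cup J(t))$. These links, together with the guests having $s_j>t$, form a packing on $Y$. At $y=1-t$, the function $A$ of Corollary 3 therefore satisfies
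$$\frac{A(y)}y\ \ge\ p(B)-c\bigl(S\cup J(t)\bigr)+\sum_{j:\,s_j>t}\bigl(\alpha_j+(1-t)\beta_j\bigr).$$
Integrating gives
$$X\ge(1-\delta)\Bigl[p(B)-\int_0^1c\bigl(S\cup J(t)\bigr)\,dt+\sum_j\Bigl(s_j(\alpha_j+\beta_j)-\frac{s_j^2}2\beta_j\Bigr)\Bigr].$$
Together with (2), this proves (1). ∎

**The algorithm.** Run the procedure of Lemma 2 on $V$, with $d=3$, $\Lambda=n$ and accuracy $\varepsilon$. The oracle applies Lemma 6 to every host. It returns the most profitable exchange found, or the empty exchange if that is better. Output the items of the final state.

By Lemma 4, the output is planar and its weight equals the total value of the final state. The algorithm is deterministic and performs $n^{O(K)}$ arithmetic operations. All values and prices are sums of polynomially many input weights, each multiplied by bounded powers of the grid points in Lemma 2. They therefore have polynomial bit length.

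## 5. Proof of Theorem A

Take $H$ from Lemma 5 and put $W=w(H)$. In this section, sums over clusters omit the root. The random choices below are used only in the analysis.

### 5.1 Comparison hosts and guests

For each non-root cluster $D$, choose a pole $r_D\in P(D)$ uniformly and independently. Let $S_D$ be the star of links from $r_D$ to $D$. The stars $S_D$ are link-disjoint. Their union is a forest, since it assigns to each vertex of $H-\rho$ one link leading to a proper ancestor cluster.

Define the following weights in $H$:

- $x_D$ is the weight of the edges inside $D$;
- $u_D$ is the weight of the edges from $D$ to $r_D$;
- $u'_D$ is the weight of the edges from $D$ to its other pole, if there is one.

The *host of $D$* is $(S_D,H[D\cup\{r_D\}])$. Its polynomial is
$$g_D(z)=z\,u_D+z^2x_D.$$

These hosts form a packing, and $\mathbb E\sum_D(u_D+x_D/2)\ge W/2$. So Corollary 3, with the catalog of all hosts, already approaches the ratio 1/2. Guests will recover part of the remaining weights $u'_D$.

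We declare some two-pole clusters *active*. Let $D$ have two poles and let $C$ be its parent. By Lemma 5(b), $C$ is not the root, and there are two cases.

- **Both poles of $D$ lie in $C$.** Then $D$ is always active. Put $\ell_D=2$.
- **One pole lies in $C$ and the other, $b$, lies in $P(C)$.** If $|P(C)|=2$, then $D$ is active exactly when $r_C=b$. If $|P(C)|=1$, then $r_C=b$ always holds, and an independent fair coin decides whether $D$ is active. Either way, $D$ is active with probability 1/2. Put $\ell_D=1$.

Whether $D$ is active is independent of $r_D$.

If $D$ is active, both its poles lie in the host of $C$, at distance $\ell_D$ in $S_C$. They are adjacent by Lemma 5(c). So $H[D\cup P(D)]$, with $a=r_D$, is a guest of that host. Its links are $S_D$, and
$$\alpha_D+\beta_D=g_D(z)+z^{1+\ell_D}u'_D,\qquad \beta_D=z^2x_D.$$

Put $s_D=z^{\ell_D-1}/2$ for active clusters and $s_D=0$ for all others. Thus $s_D\le1/2$. For active $D$,
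$$s_D(\alpha_D+\beta_D)-\frac{s_D^2}2\beta_D=s_D\,g_D(z)+z^{2\ell_D}\Bigl(\frac{u'_D}2-\frac{x_D}8\Bigr).\tag{3}$$

Define
$$\Gamma(z)=\sum_D\bigl(z\,u_D+z^2x_D\bigr)+\sum_{D\text{ active}}z^{2\ell_D}\Bigl(\frac{u'_D}3-\frac{x_D}{12}\Bigr).$$
The function $\Gamma(z)/z$ is nonnegative and nondecreasing on $(0,1]$, because both $z-z/12$ and $z-z^3/12$ are.

### 5.2 The guarantee of the oracle

**Lemma 7.** *The oracle satisfies the hypothesis of Lemma 2 with $\Lambda=n$ and*
$$A(z)=(1-2\varepsilon)\max\{zW/3,\ \mathbb E\,\Gamma(z)\}.$$

*Proof.* The function $A(z)/z$ is nondecreasing by the preceding remark. Fix $z,B,p$, and let $\pi\ge0$ be the profit obtained by the oracle. Fix any outcome of the random choices.

For every non-root cluster $C$ we use the bound (1) twice:

- with multiplier 1, for the host of $C$ with its active children $D$ as guests and the numbers $s_D$;
- with multiplier $1/2-s_C$, for the host of $C$ with no guests.

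Each use is a lower bound on $\pi$, and the multipliers sum to at most $3n/2$. We add up these bounds.

*Values.* By (3), each $g_D(z)$ receives the total coefficient $1+s_D+(1/2-s_D)=3/2$. So the bracketed terms of (1) sum to $\frac32\Gamma(z)$.

*Costs.* Let $J_C(t)$ be the union of the stars $S_D$ over the children $D$ of $C$ with $s_D>t$. It is empty for $t\ge1/2$. The cost terms of (1) therefore sum to
$$\frac12\sum_Cc(S_C)+\int_0^{1/2}\Bigl[\sum_Cc\bigl(S_C\cup J_C(t)\bigr)+\sum_{D:\,s_D\le t}c(S_D)\Bigr]dt.\tag{4}$$
By Lemma 1, $\sum_Cc(S_C)\le p(B)$.

For fixed $t$, split the forests in the integrand into two families. The first contains $S_C\cup J_C(t)$ for each $C$ of even depth in the cluster tree, and $S_D$ for each $D$ of odd depth with $s_D\le t$. The second is defined with the parities swapped. Within either family, each star is used at most once. By Lemma 1, each family costs at most $p(B)$. Hence (4) is at most $\frac32p(B)$.

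Combining these estimates and dividing by $3/2$ gives
$$n\pi\ \ge\ (1-\delta)\Gamma(z)-(1+n\delta)\,p(B)\ \ge\ (1-\varepsilon)\Gamma(z)-(1+\varepsilon)\,p(B).$$
Divide by $1+\varepsilon$ and use $\pi\ge0$ to obtain
$$n\pi\ge(1-2\varepsilon)\Gamma(z)-p(B).$$
Since $\pi$ does not depend on the random choices, we may replace $\Gamma(z)$ by its expectation.

Finally, by (F2), $H$ contains a forest of weight at least $W/3$. Apply (1) to each of its edges, viewed as a two-vertex host with no guests. Summing and using Lemma 1 gives
$$n\pi\ge(1-\varepsilon)\,zW/3-(1+\varepsilon)\,p(B).$$
As before, this implies $n\pi\ge(1-2\varepsilon)zW/3-p(B)$. ∎

### 5.3 The ratio

Let $q=1/7$. By Lemmas 2 and 7, the output has weight at least
$$(1-\varepsilon)(1-2\varepsilon)\Bigl[\frac{qW}3+\int_q^1\frac{\mathbb E\,\Gamma(z)}z\,dz\Bigr].\tag{5}$$
The bracket is linear in the edge weights of $H$. We bound the coefficient of each edge.

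For a two-pole cluster $D$, put
$$\kappa_D=\Pr[D\text{ is active}]\cdot\int_q^1z^{2\ell_D-1}\,dz.$$
In the two cases of Section 5.1, this equals $(1-q^4)/4$ and $(1-q^2)/4$ respectively. So $12/49\le\kappa_D\le1/4$. For a one-pole cluster, put $\kappa_D=0$.

By Lemma 5(a), there are three kinds of edges.

1. An edge inside a cluster $D$ has coefficient
$$\frac q3+\frac{1-q^2}2-\frac{\kappa_D}{12}\ \ge\ \frac1{21}+\frac{24}{49}-\frac1{48}=\frac{405}{784}.$$

2. An edge from a two-pole cluster $D$ to one of its poles is counted in $u_D$ or in $u'_D$ with probability 1/2 each, independently of whether $D$ is active. Its coefficient is
$$\frac q3+\frac{1-q}2+\frac{\kappa_D}6\ \ge\ \frac1{21}+\frac37+\frac2{49}=\frac{76}{147}>\frac{405}{784}.$$

3. An edge from a one-pole cluster to its pole has coefficient $q/3+(1-q)=19/21$.

Since $W\ge(1-\varepsilon)\mathrm{OPT}$ and $405/784>0.5165$, the output has weight at least
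$$(1-4\varepsilon)\cdot\frac{405}{784}\cdot\mathrm{OPT}\ \ge\ 0.516\cdot\mathrm{OPT}.$$
This proves Theorem A. ∎

## 6. Proof of Theorem B

In parts 1 and 3 we lose a factor $1-O(\varepsilon)$, which suffices after rescaling $\varepsilon$.

**1. Bounded degree.** By (F3), an optimal subgraph of the original input has a subgraph of weight $W\ge(1-\varepsilon)\mathrm{OPT}$ whose components have size at most a constant $K'$. Use Corollary 3 with the catalog of all pieces on between 2 and $K'$ vertices.

Putting a star of links on each nontrivial component gives $A(z)\ge z^2W$. The single edges of a heaviest forest give $A(z)\ge zW/3$. Hence
$$\int_0^1\frac{A(z)}z\,dz\ \ge\ W\int_0^1\max\{1/3,\,z\}\,dz=\frac59W.$$
The output is planar by Lemma 4.

**2. Series-parallel subgraphs.** The $K_4$-minor-free graphs are planar, are closed under minors, and are closed under both gluing operations of (F1). So the algorithm and analysis of Theorem A apply with "planar" replaced by "$K_4$-minor-free".

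These graphs are 2-degenerate and hence are unions of two forests. The term $qW/3$ in (5) therefore improves to $qW/2$. With $\varepsilon=10^{-4}$, the ratio is at least $(1-4\varepsilon)(405/784+1/42)>0.54$.

**3. Outerplanar subgraphs.** Apply (F3′) to an optimal outerplanar subgraph, obtaining $H$. A 2-connected outerplanar graph is Hamiltonian, so each block of $H$ has at most $L$ vertices. Use Corollary 3 with the catalog of all outerplanar pieces on between 2 and $L$ vertices. Gluing at one vertex preserves outerplanarity, so the proof of Lemma 4 shows that the output is outerplanar.

For the analysis, extend each nontrivial block of $H$ to a maximal outerplanar graph on the same vertices. Such a graph is built from one edge by repeatedly joining a new vertex $v$ to both ends of an existing edge $ab$. Make the first edge a link. At each later step, make one of $va$ and $vb$ a link, uniformly and independently.

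The links form a spanning tree of each block, and these trees together form a forest. So the blocks give a packing.

Let $\lambda(e)$ be the length of the link path between the ends of $e$. The first edge has $\lambda=1$. A new edge has $\lambda=1$ with probability 1/2, and otherwise has $\lambda=1+\lambda(ab)$. By induction, $\Pr[\lambda(e)>k]\le2^{-k}$ for all integers $k\ge0$. Therefore
$$\mathbb E\,\frac1{\lambda(e)}\ \ge\ \sum_{k\ge1}\frac{2^{-k}}k=\ln2.$$
For every outcome, $A(z)\ge\sum_{e\in E(H)}w(e)z^{\lambda(e)}$. Integrating and taking expectations gives $\int_0^1A(z)\,dz/z\ge w(H)\ln2$. ∎
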